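\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{algo}[thm]{Algorithm}
\newtheorem{rk}[thm]{Remark}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\AI}{{\mathrm{AI}}}
\newcommand{\cl}{{\mathrm{cl}}}
\newcommand{\Maj}{{\mathrm{MAJ}}}
\newcommand{\Mod}{{\mathrm{MOD}}}

\begin{document}

\title[Formulas with free parity gates]{On the multiplicative complexity of Boolean
formulas with free parity gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Boolean formulas in which parity gates and occurrences of variables are free, so that
only the nonlinear gates are counted. To our knowledge, no explicit function of $n$ bits was known to
need more than $O(n)$ such gates. We prove that majority needs $n2^{\Omega((\log n)^{1/4})}$ of them,
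and that so does every function whose algebraic immunity is linear in $n$. This follows from a
structure theorem: a formula with $M$ nonlinear gates is a decision list whose tests are polynomials
over $\FF_2$ of degree $O(M/2^{c(\log M)^{1/4}})$. The tests are built by exploring the formula step by
step, as Delattre and Fournier explore a game tree, each step pruning many leaves in proportion to
its cost. We deduce that formulas with $O(n)$ nonlinear gates can be learned in time $2^{o(n)}$ under
any distribution. We finally show that the structure theorem becomes false if the exponent $1/4$ is
replaced by a number larger than $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulas with free parity gates}
Every Boolean gate with two inputs is either affine over $\FF_2$ or, up to negations, a product.
The multiplicative complexity of a function is the number of products needed to compute it when
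affine gates cost nothing. A function of degree $d$ needs $d-1$ products, see Schnorr \cite{schnorr}.
This gives at most $n-1$ for a function of $n$ bits, and finding an explicit function which needs
a superlinear number of products is a well-known open problem for circuits.

We study the same question for formulas, where each gate is used only once, and we call $M(f)$ the
least number of products in a formula for $f$. As far as we know, no superlinear bound was
available here either. Let us recall why the usual methods do not give one.

The bounds on the size of formulas over the full binary basis count occurrences of variables.
This is the case of the bound $n^2/\log n$ given by the method of Nechiporuk \cite{nech}, and of the
bound $n\log n$ of Fischer, Meyer and Paterson \cite{fmp} for majority. But each input of a product
may contain a parity of $n$ variables, so that a formula with $M$ products may have about $Mn$ leaves.
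Even a quadratic bound on the size thus yields only a linear bound on $M(f)$. The proofs do not
adapt: they fix most of the variables, and this does not remove a leaf which is a long parity.

Tal \cite{tal} and Kabanets {\it et al.} \cite{kklmo} obtained nearly quadratic bounds for formulas
with AND and OR gates which have parities at the leaves. They use the low real approximate degree of such
formulas, which is lost when parity gates may appear anywhere. Indeed, their hard function is
the inner product (or its generalization), which needs fewer than $n$ products.

One may finally cut the formula into small pieces and prescribe the value of each piece. This
shows that $f$ is constant on the set of solutions of a few equations of low degree, see Golovnev,
Kulikov and Williams \cite{gkw} for this point of view. But the sum of the degrees is then of order
$M$, and the bound obtained from this sum is again linear.

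\subsection{Our goal}
We show that this sum of degrees can be made much smaller than $M$. Namely, on any nonempty set of
inputs, a formula with $M$ products can be made constant, without emptying the set,
by a polynomial equation of degree $O(M/2^{c(\log M)^{1/4}})$. For majority, such an equation must have
degree at least $n/2$. Hence majority needs $n2^{\Omega((\log n)^{1/4})}$ products, which is more than
$n(\log n)^a$ for every $a$. This settles the question for formulas. By contrast, every
symmetric function has a circuit with $n+O(\sqrt n)$ products, see Boyar, Peralta and Pochuev \cite{bpp}.

We do not obtain a bound of the form $n^{1+\varepsilon}$, and we will see that the quantity we
study cannot provide one.

\subsection{Exploring a tree step by step}
Our rule for selecting a node is modelled on the work of Delattre and Fournier \cite{df} on Monte-Carlo tree search. They
estimate the value of a game tree by successive observations, each chosen for its
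immediate gain alone. The effect of an observation on the root is a local effect multiplied
by one factor for each edge of the branch. The best place to observe is thus found by a backward
recursion followed by a descent from the root, and a vanishing factor prunes a whole subtree.

Our exploration resembles this scheme, with different ingredients. Our knowledge is a set of inputs rather than a
conditional law. An observation is a polynomial equation, its cost is its degree, and its gain is the
number of leaves it prunes. The work consists in showing that a large formula always offers a step whose
gain is $K$ times its cost.

The difficulty is that a parity gate prunes nothing, and that the small terms added between two
products hide the value which would prune. We introduce an index, which is again a product of
local factors along the branch, and we descend to the node where it is maximal. Just below this node,
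the added terms carry few leaves. We can afford to make them all constant, by induction on $K$, and
what remains is an AND/OR tree. The same argument, with OR in place of parity, reduces this tree
to a single product, which one cheap observation makes constant.

\subsection{Other related work}
Removing many leaves at a small cost is also the principle of the method of Subbotovskaya \cite{sub}.
Seto and Tamaki \cite{st} extended it to formulas with parity gates in a satisfiability
algorithm, in which parity gates are counted. The least degree of an equation making a function constant is
its algebraic immunity, introduced in cryptography by Meier, Pasalic and Carlet \cite{mpc}. It is known for
majority, see Dalai, Maitra and Sarkar \cite{dms}, and Beck and Li \cite{bl} studied it for modular counting.

Concerning learning, Servedio and Tan \cite{sertan} treat formulas with $n^{1.99}$ leaves over the full
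binary basis in time $2^{n-n^{\Omega(1)}}$, and the algorithm of \cite{kklmo}, which runs in time
$2^{O(n/\log n)}$, allows parities only at the leaves.

\subsection{Organization of the paper}
Section \ref{results} contains the definitions and the statements. We describe the exploration and the
choice of a node in Section \ref{prelim}, and we prove the main theorem in Section \ref{proof}.
Its two corollaries are derived in Section \ref{appli}. Section \ref{fails} contains the example
which limits the method.

\section{Notation and main results}\label{results}

\subsection{Notation}
Logarithms are in base $2$. We identify a function $f:\{0,1\}^n\to\FF_2$ with its multilinear polynomial
over $\FF_2$, and we denote its degree by $\deg f$. Constants have degree $0$. We write $|x|$ for the number of
ones of $x$.

A \emph{formula} is a binary tree whose leaves are variables or constants and whose gates are arbitrary
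Boolean functions of two bits. A gate which is not affine has the form $(u,v)\mapsto(u+a)(v+b)+c$ with
$a,b,c\in\FF_2$, and is called \emph{nonlinear}. We denote by $M(f)$ the least number of nonlinear gates in a
formula computing $f$.

\subsection{Observations}

\begin{defi}
Let $V\subset\{0,1\}^n$ be nonempty and let $c\geq0$.

(i) An \emph{observation of cost $c$} on $V$ is a polynomial $P$ of degree at most $c$ such that
$V'=\{x\in V:P(x)=1\}$ is nonempty. It \emph{settles} $f$ if $f$ is constant on $V'$.

(ii) We call $w(f)$ the least $c$ such that $f$ can be settled at cost $c$ on every nonempty set $V$.
\end{defi}

The algebraic immunity $\AI(f)$ is the least cost at which $f$ can be settled on $V=\{0,1\}^n$.
We will constantly use the following facts.

\begin{rk}\label{basic}
(i) Costs add up: if $P$ is an observation on $V$ leading to $V'$ and $Q$ is an observation on $V'$ leading
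to $V''$, then $PQ$ is an observation on $V$ leading to $V''$.

(ii) We have $\AI(f)\leq w(f)\leq\deg f$.
\end{rk}

For the last inequality, take $P=f$ if $f$ takes the value $1$ on $V$, and $P=1$ otherwise.

By removing the sets $V'$ one after the other from the cube, we can write $f$ as a
\emph{decision list}: there are polynomials $P_1,P_2,\dots$ of degree at most $w(f)$ and bits $b_1,b_2,\dots$ such that
$f(x)=b_i$, where $i$ is the first index with $P_i(x)=1$.

\subsection{Main result}

\begin{thm}\label{main}
For every Boolean function $f$ and every integer $k\geq0$,
\begin{equation}\label{main1}
w(f)\leq 2^{-k}(2M(f)+1)+2^{(4k+12)^4}.
\end{equation}
Consequently, if $w(f)\geq2$,
\begin{equation}\label{main2}
2M(f)+1\geq w(f)\,2^{\frac14(\log(w(f)/2))^{1/4}-5}.
\end{equation}
\end{thm}

The number of variables plays no role in this statement. We have not tried to optimize the constants.

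\subsection{Explicit functions}
We set $\Maj_n(x)=1$ if and only if $|x|>n/2$, and $\Mod^m_n(x)=1$ if and only if $m$ divides $|x|$.

\begin{cor}\label{explicit}
For all $n$ large enough, we have
$$
M(f)\geq n\,2^{(\log n)^{1/4}/5}
$$
in each of the following cases.

(i) $f$ is any function of $n$ bits with $\AI(f)\geq n/8$.

(ii) $f=\Maj_n$.

(iii) $f=\Mod^m_n$, where $3\leq m\leq n/8$ and $m$ is not a power of $2$.
\end{cor}

\subsection{Learning}

\begin{cor}\label{learn}
Let $\alpha,\delta\in(0,1)$. There is an algorithm with the following property. Let $f$ be a function of
$n$ bits with $M(f)\leq n\,2^{(\log n)^{1/4}/8}$ and let $\mu$ be any law on $\{0,1\}^n$. From independent
examples $(x,f(x))$ with $x\sim\mu$, the algorithm produces, with probability at least $1-\delta$, a function
$g$ such that $\mu(g\neq f)\leq\alpha$. Its running time is polynomial in $1/\alpha$, in $\log(1/\delta)$ and in
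$2^{n'}$, where $n'=n\,2^{-(\log n)^{1/4}/15}$.
\end{cor}

\subsection{A polynomial saving fails}
One might hope that $w(f)=O(M(f)^{1-\varepsilon})$. This is false, even without parity gates.

\begin{prop}\label{limit}
For infinitely many $\ell$, there is a formula with AND, OR and NOT gates and with $\ell$ leaves, carrying
distinct variables, which computes a function $f$ such that $w(f)\geq\ell\,2^{-3\sqrt{\log\ell}}$.
\end{prop}

Hence the best exponent in \eqref{main2} lies between $1/4$ and $1/2$. We do not know its value.

\section{Preliminaries}\label{prelim}

\subsection{Two kinds of trees}
We use the same letter for a node, for the subtree below it and for the function it computes. Each leaf
has a weight, and $\ell(v)$ is the total weight of the leaves below $v$.

\begin{defi}
(i) A \emph{$+$-tree} is a binary tree with gates $+$ and $\times$. Each leaf is a constant, of weight $0$,
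or a nonconstant affine function, of weight $1$.

(ii) A \emph{$\vee$-tree} is a binary tree with gates $\vee$ and $\times$. Each leaf is a constant, of weight
$0$, or an \emph{atom}. An atom is a $+$-tree $z$ with $\ell(z)\geq1$, regarded as a single leaf of weight $\ell(z)$.

(iii) We write $\boxplus$ for $+$ or $\vee$, according to the kind of the tree. We set $d(v)=\ell(v)$ if $v$ is a leaf, and
$$
d(u\boxplus u')=\max\{d(u),d(u')\},\qquad d(u\times u')=d(u)+d(u').
$$
\end{defi}

In both cases $d(v)\leq\ell(v)$ and $\deg v\leq\ell(v)$, and $d(v)>0$ as soon as $\ell(v)>0$. Since
$u\vee u'=(u+1)(u'+1)+1$, every $\vee$-tree can be rewritten as a $+$-tree of the same weight.

\begin{lem}\label{normal}
Every function $f$ is computed by a $+$-tree of weight at most $2M(f)+1$.
\end{lem}

\begin{proof}
We argue by induction on the number $M$ of nonlinear gates of a formula. Expanding the affine gates
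at the top, we write the formula as an affine function plus a sum of products $G_i\times G_i'$.
Here $G_i$ and $G_i'$ are formulas with $M_i$ and $M_i'$ nonlinear gates, and
$\sum_i(M_i+M_i'+1)\leq M$. This gives a $+$-tree of weight at most
$1+\sum_i(2M_i+1+2M_i'+1)\leq2M+1$.
\end{proof}

We have two elementary observations at our disposal.

\begin{lem}\label{moves}
Let $V$ be nonempty.

(i) Any node $v$ of a tree of either kind can be settled on $V$ at cost $d(v)$.

(ii) If a function $u$ vanishes at some point of $V$, any product having $u$ as a factor can be settled on $V$ at
cost $\deg u$.
\end{lem}

\begin{proof}
For (ii), use $P=1+u$. For (i) in a $+$-tree, we have $\deg v\leq d(v)$ and Remark \ref{basic} applies.

Consider now a $\vee$-tree. If $v$ vanishes on $V$, use $P=1$. Otherwise fix $x\in V$ with $v(x)=1$. For each
node $u$ with $u(x)=1$, we build by induction a polynomial $P_u$ of degree at most $d(u)$ such that $P_u(x)=1$ and
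$u=1$ on $\{P_u=1\}$. At a leaf, $P_u=u$. At a gate $\vee$, we take the polynomial of a child which equals
$1$ at $x$. At a gate $\times$, we multiply the polynomials of the two children. Then $P_v$ settles $v$.
\end{proof}

\subsection{The algorithm}
A tree is \emph{clean} if no gate $\times$ has a child of weight $0$. A subtree of weight $0$ computes a constant,
so we can clean any tree by the rules $u\times1\to u$ and $u\times0\to0$. This preserves the function and does
not increase the weight.

\begin{algo}\label{greedy}
Fix $K\geq2$, a tree $T$ and a nonempty set $V$.

{\bf Step.} Clean $T$. Look for a node $v$ with $\ell(v)>0$ which can be settled on $V$ at cost $\ell(v)/K$.
If there is one, make this observation, replace $V$ by the resulting set $V'$, replace the subtree $v$ by its
constant value on $V'$, and repeat.

{\bf Conclusion.} When there is no such node, settle $T$ at cost $\ell(T)$.
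\end{algo}

We say that the pair $(T,V)$ is \emph{$K$-stuck} if $T$ is clean, if $\ell(T)>0$, and if no node $v$ with
$\ell(v)>0$ can be settled on $V$ at cost $\ell(v)/K$.

\begin{lem}\label{stuck}
Let $\cC$ be the class of all $+$-trees, or the class of all $\vee$-trees whose atoms have weight at most $\sigma$.
Assume that $\ell(T)\leq B$ for every $K$-stuck pair $(T,V)$ with $T\in\cC$. Then $w(T)\leq\ell(T)/K+B$ for every $T\in\cC$.
\end{lem}

\begin{proof}
Run Algorithm \ref{greedy}. The current tree remains in $\cC$ and agrees with the initial tree on the current
set. A step of cost $\ell(v)/K$ lowers the weight by at least $\ell(v)$. Hence the algorithm stops, and its steps
cost at most $\ell(T)/K$ in total. The final tree has weight $0$ or belongs to a stuck pair, so that
the conclusion costs at most $B$.
\end{proof}

\subsection{Selection of a node}
It remains to show that a large tree is never stuck. The next lemma tells us where to look.

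\begin{lem}\label{select}
Let $K\geq2$, $W\geq2$, $\eta\in(0,1)$, $\sigma\geq1$ and $\Theta\geq\sigma KW$. Let $(T,V)$ be a $K$-stuck pair, where
$T$ is a tree of either kind whose leaves have weight at most $\sigma$. Assume that
\begin{equation}\label{large}
\ell(T)\geq\Theta\,(WK^2)^{(\log K)/\eta}.
\end{equation}
Then there are a node $v$ with $\ell(v)\geq\Theta$, some nodes $z_1,\dots,z_p$ of positive weight below $v$, and some trees
$S_1,\dots,S_{p-1}$ of the same kind as $T$, with the following properties.

(i) The function $v$ is obtained from $z_1,\dots,z_p$ by $p-1$ operations of the form
$$
(G_1,G_2)\mapsto(G_1\times G_2)\boxplus S_j,
$$
each $z_i$ and each $S_j$ being used once.

(ii) We have $p\leq WK^2$ and $\sum_i\ell(z_i)\leq\ell(v)$, and $\ell(z_i)\leq\ell(v)/W$ for all $i$.

(iii) We have $\sum_j\ell(S_j)\leq\eta\,\ell(v)$.
\end{lem}

\begin{proof}
\emph{Step 1.} Since $(T,V)$ is stuck, Lemma \ref{moves}-(i) gives
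\begin{equation}\label{st1}
d(u)>\ell(u)/K\quad\hbox{for every node $u$ with $\ell(u)>0$.}
\end{equation}
Next let $u$ be a child of a gate $\Pi$ of type $\times$. Then $\ell(u)>0$ because $T$ is clean. So $u$ is not constant on
$V$, since otherwise it would be settled at cost $0$. By Lemma \ref{moves}-(ii), $\Pi$ can be settled at cost
$\ell(u)$, whence
\begin{equation}\label{st2}
\ell(u)>\ell(\Pi)/K.
\end{equation}

\emph{Step 2.} Here we choose $v$. Only nodes of positive weight are considered. Put
$$
\varepsilon=\frac{\eta}{\log(WK^2)}\qquad\hbox{and}\qquad I(u)=\frac{d(u)}{\ell(u)^{1-\varepsilon}}.
$$
For $y$ a child of $u$, set $U(y)=I(y)/I(u)$, and define $Z$ by backward induction:
$$
Z(u)=\max\big(\{1\}\cup\{U(y)Z(y):y\hbox{ child of }u\}\big).
$$
Thus $Z(u)$ is the largest product of factors $U$ along a branch starting from $u$, the empty branch included.
In other words, $I(u)Z(u)$ is the maximum of $I$ on the subtree $u$. We start from the root, we go down by following
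the largest value of $UZ$, and we stop at the first node $v$ such that $Z(v)=1$. The product $IZ$ is constant along this
descent, so that $v$ maximizes $I$ on the whole tree.

Using $d(v)\leq\ell(v)$ and \eqref{st1} at the root, we find
$$
\ell(v)^\varepsilon\geq I(v)\geq I(T)>\ell(T)^\varepsilon/K.
$$
Since $K^{1/\varepsilon}=(WK^2)^{(\log K)/\eta}$, we deduce from \eqref{large} that $\ell(v)\geq\Theta$.

\emph{Step 3.} Here we decompose $v$. Set $\tau=\ell(v)/W$, so that $\tau\geq\sigma K$, and consider a node $G$ with
$\ell(G)>\tau$. Write $G$ as the $\boxplus$ of its \emph{summands}, that is, of its maximal subtrees whose root is not a
gate $\boxplus$. One summand $\Pi$ satisfies $d(\Pi)=d(G)$. By \eqref{st1}, $d(\Pi)>\tau/K\geq\sigma$, so that $\Pi$ is not a
leaf. Hence $\Pi=G_1\times G_2$. Let $S$ be the $\boxplus$ of the other summands, with $S=0$ if there are none. Then
$G=(G_1\times G_2)\boxplus S$ as a function, and
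\begin{equation}\label{split}
d(G)=d(G_1)+d(G_2),\qquad\ell(G)=\ell(G_1)+\ell(G_2)+\ell(S).
\end{equation}
Furthermore, by \eqref{st2} and \eqref{st1}, for $i=1,2$,
$$
\ell(G_i)>\ell(\Pi)/K\geq d(G)/K>\tau/K^2.
$$

We split $v$ in this way, then each of the nodes $G_1,G_2$ whose weight exceeds $\tau$, and so on. We end with some nodes
$z_1,\dots,z_p$ and some trees $S_1,\dots,S_{p-1}$ satisfying (i) and
\begin{equation}\label{frontier}
\frac{\ell(v)}{WK^2}<\ell(z_i)\leq\frac{\ell(v)}{W}.
\end{equation}
By \eqref{split}, we have $\ell(v)=\sum_i\ell(z_i)+\sum_j\ell(S_j)$. Point (ii) follows.

\emph{Step 4.} We finally check (iii). We know that $I(z_i)\leq I(v)$. Together with \eqref{frontier} and the equality
$(WK^2)^\varepsilon=2^\eta$, this gives
$$
d(z_i)\leq d(v)\,\frac{\ell(z_i)}{\ell(v)}\Big(\frac{\ell(v)}{\ell(z_i)}\Big)^\varepsilon
\leq2^\eta\,d(v)\,\frac{\ell(z_i)}{\ell(v)}.
$$
But $\sum_id(z_i)=d(v)>0$ by \eqref{split}. Summing over $i$, we find
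$\sum_i\ell(z_i)\geq2^{-\eta}\ell(v)\geq(1-\eta)\ell(v)$, which is (iii).
\end{proof}

\section{Proof of the main result}\label{proof}

For an integer $k\geq0$ and a number $B\geq1$, we call $H(k,B)$ the assertion
$$
\hbox{every $+$-tree $T$ satisfies}\quad w(T)\leq2^{-k}\ell(T)+B.
$$
Throughout the section, we write
$$
K=2^k,\qquad h=k+3,\qquad A=2^{120h^2}.
$$
We first show that $H(k,B)$ implies a bound for $\vee$-trees with a coefficient eight times smaller.

\begin{prop}\label{andor}
Assume $H(k,B)$ and let $\sigma\geq B$. Every $\vee$-tree $T$ whose atoms have weight at most $\sigma$ satisfies
$$
w(T)\leq\frac{\ell(T)}{8K}+A\sigma.
$$
\end{prop}

\begin{proof}
By Lemma \ref{stuck}, it suffices to find a contradiction when $(T,V)$ is $8K$-stuck and $\ell(T)>A\sigma$.

\emph{Step 1.} We apply Lemma \ref{select} with $8K$ in place of $K$ and with
$$
W=32K,\qquad\eta=1/32,\qquad\Theta=2^{15}K^4\sigma.
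$$
We have $\Theta\geq\sigma(8K)W$ and $W(8K)^2=2^{11}K^3=2^{3h+2}$. Condition \eqref{large} holds because, for $h\geq3$,
$$
(4h+3)+32h(3h+2)=96h^2+68h+3\leq120h^2.
$$
We thus get $v$, the nodes $z_i$ and the trees $S_j$, with $p\leq2^{11}K^3$.

\emph{Step 2.} Each $S_j$ can be rewritten as a $+$-tree of the same weight. Using $H(k,B)$, we settle the $S_j$ one after
the other. This leads to a nonempty set $V'\subset V$ on which they are all constant, and costs at most
$$
\frac1K\sum_j\ell(S_j)+pB\leq\frac{\ell(v)}{32K}+2^{11}K^3\sigma\leq\frac{\ell(v)}{32K}+\frac{\ell(v)}{16K},
$$
since $\ell(v)\geq\Theta$.

\emph{Step 3.} On $V'$, each operation $(G_1\times G_2)\vee S_j$ returns either $G_1\times G_2$ or the constant $1$. Hence $v$
coincides on $V'$ with a product, possibly empty, of some of the $z_i$. If all its factors equal $1$ on $V'$, then $v$ is already
settled. Otherwise Lemma \ref{moves}-(ii) settles it at cost $\max_i\ell(z_i)\leq\ell(v)/(32K)$.

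Adding the costs, we have settled $v$ on $V$ at cost $\ell(v)/(8K)$. This is impossible for an $8K$-stuck pair.
\end{proof}

We now come back to $+$-trees.

\begin{prop}\label{double}
$H(k,B)$ implies $H(k+1,2^{1000h^3}B)$.
\end{prop}

\begin{proof}
By Lemma \ref{stuck}, it suffices to find a contradiction when $T$ is a $+$-tree, $(T,V)$ is $2K$-stuck and
$\ell(T)>2^{1000h^3}B$.

\emph{Step 1.} We set $W=8KA$ and $Q=W(2K)^2$. We apply Lemma \ref{select} with $2K$ in place of $K$, with this $W$ and with
$$
\sigma=1,\qquad\eta=1/8,\qquad\Theta=8KQB.
$$
We have $\Theta\geq2KW$, $\log Q=120h^2+3h-4\leq121h^2$ and $\log(2K)/\eta=8(h-2)$. Condition \eqref{large} holds because
$$
h+121h^2+8(h-2)\cdot121h^2\leq1000h^3.
$$
We thus get $v$, the nodes $z_i$ and the trees $S_j$, with $p\leq Q$.

\emph{Step 2.} Using $H(k,B)$, we settle the $S_j$ one after the other. This leads to a nonempty set $V'\subset V$, and costs at most
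$$
\frac1K\sum_j\ell(S_j)+pB\leq\frac{\ell(v)}{8K}+QB\leq\frac{\ell(v)}{4K},
$$
since $\ell(v)\geq\Theta$.

\emph{Step 3.} On $V'$, each operation $(G_1\times G_2)+S_j$ is either the product or its negation. We push the negations down to
the $z_i$ by De Morgan's laws. We see that $v$ coincides on $V'$ with a $\vee$-tree $T'$ having, for each $i$, one atom equal to
$z_i$ or to $z_i+1$. Thus $\ell(T')\leq\ell(v)$, and the atoms of $T'$ have weight at most $\sigma'=\ell(v)/W$. Since
$\sigma'\geq\Theta/W\geq B$, Proposition \ref{andor} allows us to settle $T'$ on $V'$ at cost
$$
\frac{\ell(v)}{8K}+A\,\frac{\ell(v)}{W}=\frac{\ell(v)}{4K}.
$$

Adding the costs, we have settled $v$ on $V$ at cost $\ell(v)/(2K)$. This is impossible for a $2K$-stuck pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assertion $H(0,1)$ holds because $w(T)\leq\deg T\leq\ell(T)$. By Proposition \ref{double}, $H(k,B_k)$ holds for all $k$, where
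$$
\log B_k=1000\sum_{i=3}^{k+2}i^3\leq250(k+3)^4\leq(4k+12)^4.
$$
With Lemma \ref{normal}, this proves \eqref{main1}.

Assume now that $w(f)\geq2$, and set $t=(\log(w(f)/2))^{1/4}$ and $k=\lfloor t/4\rfloor-3$. If $k\geq0$, the last term of
\eqref{main1} is at most $w(f)/2$, whence
$$
2M(f)+1\geq2^{k-1}w(f)\geq2^{t/4-5}w(f).
$$
If $k<0$, then $t/4<3$, and \eqref{main2} follows from $w(f)\leq\deg f\leq2M(f)+1$.
\end{proof}

\section{Explicit functions and learning}\label{appli}

For modular counting we use a lemma of Heged\H{u}s \cite{heg}, in the form stated in the introduction of
Srinivasan \cite{sri}.

\begin{lem}\label{hegedus}
Let $q$ be a power of $2$ and let $q\leq r\leq n-q$. If a polynomial over $\FF_2$ vanishes at all the points $x\in\{0,1\}^n$ with $|x|=r$,
but not at all those with $|x|=r+q$, then its degree is at least $q$.
\end{lem}

\begin{proof}[Proof of Corollary \ref{explicit}]
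The right hand side of \eqref{main2} increases with $w(f)$. Hence, for $n$ large enough, the announced bound holds as soon as
$w(f)\geq n/8$. Point (i) then follows from Remark \ref{basic}.

For (ii), we recall the classical argument showing that $\AI(\Maj_n)\geq n/2$. Let $P\neq0$ have degree less than $n/2$. It
equals $1$ at the indicator vector of any of its monomials of least degree, and this point satisfies $|x|<n/2$. Exchanging zeros and ones, we also find a
point with $P(x)=1$ and $|x|>n/2$. So $P$ does not settle $\Maj_n$.

For (iii), let $q$ be the largest power of $2$ with $4q\leq n$. Then $q>n/8\geq m$, so that there is a multiple $r$ of $m$ in
$[q,2q)$. Since $m$ does not divide $q$, it does not divide $r+q$. Let $V$ consist of the points with $|x|\in\{r,r+q\}$. An observation
$P$ which settles $f$ on $V$ vanishes on one of these two levels and not on the other. If it vanishes on level $r$, Lemma \ref{hegedus}
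gives $\deg P\geq q$. Otherwise we exchange zeros and ones and apply the lemma to level $n-r-q$, which lies in $[q,n-q]$. Thus
$w(f)\geq q>n/8$.
\end{proof}

The next proof combines the greedy algorithm of Rivest \cite{rivest} with the counting argument of Blumer {\it et al.} \cite{behw}.

\begin{proof}[Proof of Corollary \ref{learn}]
\emph{Step 1.} We may assume that $n$ is large, since for bounded $n$ the next two steps apply with $D=n$.
Set $t=(\log n)^{1/4}$ and $k=\lfloor t/5\rfloor$. Then $(4k+12)^4\leq(\log n)/2$, and \eqref{main1} gives
$$
w(f)\leq6n\,2^{-3t/40}+\sqrt n\leq D,\qquad\hbox{where }D=\lfloor n\,2^{-t/14}\rfloor.
$$
The space of polynomials of degree at most $D$ has dimension $N\leq(en/D)^D\leq2^{n'}$.

\emph{Step 2.} Draw $s=\lceil(N(N+1)+\log(1/\delta))/\alpha\rceil$ examples and let $V$ be the set of their inputs. For each $b\in\{0,1\}$,
compute a basis of the space of polynomials of degree at most $D$ which vanish on $\{x\in V:f(x)\neq b\}$. Since $w(f)\leq D$, one of
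the two bases contains a polynomial $P$ which does not vanish on the whole of $V$. Append the rule ``if $P(x)=1$, answer $b$'' to the list,
remove from $V$ the points where $P=1$, and repeat until $V$ is empty. The default answer is $0$. The resulting decision list $g$ agrees
with all the examples, and it is computed in time polynomial in $N$, $n$ and $s$.

\emph{Step 3.} Each new polynomial equals $1$ at a point where all the previous ones vanish. They are thus linearly independent, and there
are at most $N$ rules. So $g$ belongs to a fixed family of at most $2^{N(N+1)}$ functions. The probability that some member of this family
with error larger than $\alpha$ agrees with all the examples is at most $2^{N(N+1)}(1-\alpha)^s\leq\delta$.
\end{proof}

\section{A polynomial saving fails}\label{fails}

For $X$ a subset of a cube and $a\geq1$ an integer, let $\cl_a(X)$ be the set of common zeros of the polynomials of degree less than $a$
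which vanish on $X$. It contains $X$, it decreases with $a$, and $Y\subset\cl_a(X)$ implies $\cl_a(Y)\subset\cl_a(X)$.
The following lemma is the usual product of dual witnesses, used over the reals for instance by Sherstov \cite{sherstov}.

\begin{lem}\label{tensor}
Let the coordinates of a point $z$ be divided into blocks $z_i$, and let $J$ be a nonempty set of blocks. Assume that for each $i\in J$ we
are given a set $X_i$ with $z_i\in\cl_a(X_i)\setminus X_i$. Let $E$ consist of the points obtained from $z$ by choosing a nonempty subset of
$J$ and replacing, for each $i$ in this subset, the block $z_i$ by an element of $X_i$. Then $z\in\cl_{a|J|}(E)$.
\end{lem}

\begin{proof}
On polynomials of degree less than $a$, the evaluation at $z_i$ is a linear combination of evaluations at points of $X_i$. So there is a
set $R_i$ with $z_i\in R_i\subset X_i\cup\{z_i\}$ over which all these polynomials sum to zero. Let $R$ be the set of points whose block $i$ lies
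in $R_i$ for $i\in J$ and equals $z_i$ for $i\notin J$. A monomial of degree less than $a|J|$ has degree less than $a$ in some block of $J$,
so that it sums to zero over $R$. Since $z\in R\subset E\cup\{z\}$, a polynomial of degree less than $a|J|$ which vanishes on $E$ vanishes at $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
\emph{Step 1.} We say that a function $G$ has \emph{type} $(a,b)$ if there are nonempty sets $X\subset G^{-1}(1)$ and $Y\subset G^{-1}(0)$ such
that $X\subset\cl_a(Y)$ and $Y\subset\cl_b(X)$. A single variable has type $(1,1)$.

If $G$ has type $(a,b)$, then $w(G)\geq\min\{a,b\}$. Indeed, an observation settling $G$ on $V=X\cup Y$ vanishes on $X$ or on $Y$. If its
degree were less than $\min\{a,b\}$, it would vanish on the whole of $V$.

\emph{Step 2.} Let $G$ have type $(a,b)$, with sets $X$ and $Y$, and let $m\geq1$. On $4m$ disjoint blocks of variables, define
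$$
G'(u_1,v_1,\dots,u_{2m},v_{2m})=\bigwedge_{i=1}^{2m}\big(\neg G(u_i)\vee G(v_i)\big).
$$
We show that $G'$ has type $(ma,b')$, where $b'=\min\{a,mb\}$.

Let $\Omega$ be the set of points whose blocks all lie in $X\cup Y$. At such a point, the $i$-th clause is false if and only if $u_i\in X$ and
$v_i\in Y$. We call it \emph{standard} if $u_i\in X$ and $v_i\in X$. Let $\Omega_0$ consist of the points of $\Omega$ with at least $m$ standard
clauses, and set
$$
X'=\{z\in\Omega_0:G'(z)=1\},\qquad Y'=\{z\in\Omega:G'(z)=0\}.
$$
Both sets are nonempty.

If $z\in X'$, apply Lemma \ref{tensor} to the blocks $v_i$ of $m$ standard clauses, with $X_i=Y$. Each point of $E$ has a false clause.
Hence $X'\subset\cl_{ma}(Y')$.

If $z\in\Omega\setminus\Omega_0$, at least $m$ of its blocks lie in $Y$. Apply Lemma \ref{tensor} to $m$ of them, with $X_i=X$. We find that
$z\in\cl_{mb}(E)$, where the points of $E\subset\Omega$ have fewer blocks in $Y$ than $z$. By induction on this number of blocks,
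$\Omega\subset\cl_{b'}(\Omega_0)$.

If $z\in\Omega_0$ has a false clause $i$, apply Lemma \ref{tensor} to the single block $u_i$, with $X_i=Y$. We find that $z\in\cl_a(E)$, where
the points of $E$ have the same standard clauses as $z$ and one false clause fewer. By induction on the number of false clauses,
$\Omega_0\subset\cl_{b'}(X')$.

The last two inclusions give $Y'\subset\cl_{b'}(X')$, which completes the step.

\emph{Step 3.} Start from a variable and apply Step 2 $s$ times with the same $m$, where $s\geq1$. By induction, we obtain a function $f$ of type
$(m^s,m^{s-1})$, computed by a formula with $\ell=(4m)^s$ leaves carrying distinct variables. Choose $m=4^s$. Then $\log\ell=2s^2+2s$ and, by Step 1,
$$
w(f)\geq m^{s-1}=\ell\,2^{-4s}\geq\ell\,2^{-3\sqrt{\log\ell}}.\qedhere
$$
\end{proof}

\end{document}
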